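\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Boundary entropy]{Boundary entropy, the Jones index, and D-branes in the WZW model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary entropy of an arbitrary conformal boundary condition of the WZW model is given by a Jones index. No symmetry beyond the Virasoro algebra is assumed. If $g_0$ denotes the $g$-factor of a point brane, it follows that $g/g_0$ lies in $\{2\cos(\pi/n)\}\cup[2,\infty]$. We determine all branes with $g=g_0$, and we prove that every brane with $g<2g_0$ preserves a rational subalgebra of finite index. The proofs also cover minimal models and the Moonshine module. For the latter they give, in the setting of conformal nets, the bound $g\geq1$ conjectured by Friedan, Konechny and Schmidt-Colinet.
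\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact, simple and simply connected Lie group, and let $k$ be a positive integer. A D-brane in the Wess-Zumino-Witten model of $G$ at level $k$ is a boundary condition which preserves conformal invariance. Its basic numerical invariant is the $g$-factor of Affleck and Ludwig \cite{AL}. In string theory $g$ is the mass of the brane, and in statistical mechanics $\log g$ is the entropy of the boundary. The brane located at a point of $G$ has $g_0=S_{00}^{1/2}$, where $S$ is the modular matrix.

The branes which preserve the whole current algebra are well understood. They lie on integral twisted conjugacy classes and their translates \cite{AS}, and Mohrdieck and Wendt \cite{MW} have matched these classes with the integrable representations of twisted affine Lie algebras. For the current state of the classification of symmetric boundary conditions we refer to \cite{Ga}, \cite{EG}. However, a brane only has to preserve the Virasoro algebra, and for central charge $c>1$ this is not a rational problem. Many symmetry breaking branes have been constructed from subalgebras (\cite{MMS}, \cite{QS}), and all branes are known for $SU(2)$ at level one \cite{GRW}. About a general brane very little is known.

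One basic question is which values $g$ can take. Since $g$ decreases along boundary flows \cite{FK}, a lower bound limits how far a brane can decay. Friedan, Konechny and Schmidt-Colinet \cite{FKS1} derived lower bounds from Cardy's condition under a gap assumption on the bulk spectrum. For the Moonshine module they obtained $\log g>-3.02\cdot10^{-19}$. They conjectured that $g\geq1$, with equality only for the branes given by elements of the Monster \cite{FKS2}. Further bounds, for stable branes in several WZW models of low level, were found in \cite{CMW}.

The main goal of this paper is an exact formula for $g$ which holds for every conformal boundary condition. We describe a brane by the Hilbert space of open strings joining it to a point brane. The currents act on this space along a circle with one marked point, and the two halves of the circle give an inclusion of factors $N\subset M$. We prove that
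\begin{equation}\label{main}
  g=g_0\,[M:N]^{1/2}.
\end{equation}
By Jones' theorem, the masses below $2g_0$ are therefore quantized:
$$
  g/g_0\in\{2\cos(\pi/n)~|~n\geq3\}\cup[2,\infty].
$$
We deduce that the branes with $g<\sqrt2\,g_0$ are exactly the point branes, with one additional family for $E_8$ at level two. We also show that every brane with $g<2g_0$ preserves a subalgebra of finite index, and so is rational. The constant $2$ is optimal. The same arguments apply to a large class of rational theories, and they prove the conjecture on the Moonshine module for boundary conditions in the above sense.

For symmetric branes, (\ref{main}) is the Kac-Wakimoto formula for the asymptotics of characters, whose known proofs rest on modular transformations (\cite{K}, \cite{KL1}). No such transformation law is available for a general brane. Longo \cite{L2} proved an analogue for superselection sectors in which the Hamiltonian is replaced by the generator of dilations, and this is our starting point. The link between boundary conditions and subfactors goes back to \cite{LR}, and the representations we use are solitons in the sense of \cite{He1}. These ideas make (\ref{main}) a natural guess. The bare inequality $g\geq g_0$ can also be anticipated from the fact that chiral bulk fields restrict to boundary fields. To our knowledge, the formula, the gap and the rationality statement have not been proved before. The new step is the passage from dilations to the true Hamiltonian. It combines Jarzynski's identity \cite{Ja}, the uniqueness of thermal states \cite{CLTW}, and a compactness theorem for states of bounded local energy.

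\medskip

The paper is arranged as follows. In section \ref{bc}, we define conformal boundary conditions. In section \ref{index}, we express $[M:N]$ through the generator of dilations. In section \ref{gibbs}, we show that Gibbs states converge locally at high temperature. Finally, section \ref{ent} contains the proof of (\ref{main}), its two applications, and the proof of the compactness theorem.

\section{Conformal boundary conditions}\label{bc}

We identify $S^1$ with $\R/2\pi\Z$ and write $I\Subset J$ if $\bar I\subset J$. Let $\A$ be a diffeomorphism covariant conformal net on $S^1$ of central charge $c$. It acts on a separable Hilbert space $H_0$ with vacuum vector $\Omega$ and vacuum state $\omega$. We use the standard facts collected in \cite{CKLW}: the $\A(I)$ are type III factors, they depend continuously on $I$, and Haag duality and the Reeh-Schlieder and Bisognano-Wichmann theorems hold.

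Consider a unitary positive energy representation of the Virasoro algebra of central charge $c$. A smooth real function $f$, viewed as the vector field $f\partial_\theta$, gives an operator $T(f)=\sum \hat f_nL_n$. We write $L=T(1)$ for the Hamiltonian. The following facts can be found in \cite{GW}, \cite{FH}. The operator $T(f)$ is essentially self-adjoint on the smooth vectors, so that Trotter's formula applies to $T(f_1)+T(f_2)$. It is bounded below if $f\geq0$. The unitaries $e^{iT(f)}$ generate a projective representation $U$ of the universal cover of the diffeomorphism group, and
\begin{equation}\label{schwarz}
  U(\kappa)T(f)U(\kappa)^*=T(\kappa_*f)+c\,b(\kappa,f).
\end{equation}
Here $b(\kappa,f)$ is a universal multiple of $\int\bigl(\{\kappa,\theta\}+\frac12(\kappa'^2-1)\bigr)f\,d\theta$, where $\{\kappa,\theta\}$ is the Schwarzian derivative. In the vacuum representation we write $T_0$, $U_0$ and $L_0$, and we set $Z_0(\beta)=\Tr e^{-\beta L_0}$.

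Let $\F_m$ denote the level one loop group net of $Spin(m)$, which is the even part of $m$ real free fermions.

\begin{Definition}\label{adm}
We call $\A$ admissible if it is completely rational, if $\log Z_0(\beta)=O(1/\beta)$ as $\beta\to0$, and if there are inclusions
$$
  \A\subset\B\supset\B_0\subset\F_m
$$
of nets of unitary vertex operator algebras, where $\B_0\subset\B$ is a conformal inclusion of finite index.
\end{Definition}

\begin{Example}
The loop group net $\A_{G,k}$ is admissible. It is completely rational by \cite{Te}, and its vacuum character is modular. There is a homomorphism of Dynkin index one from $G$ to a group $K$ which is either $Spin(2n)$ or $E_8$. We take $\B=\A_{K,1}^{\otimes k}$. In the first case we set $\B_0=\B\subset\F_{2nk}$. In the second we set $\B_0=\F_{16}^{\otimes k}\subset\F_{16k}$, which has index $2^k$ in $\B$.

The Virasoro nets with $c<1$ are admissible by the coset construction. The Moonshine net is admissible, being a finite index extension of $48$ copies of the Ising net \cite{KL2}. Tensor products of admissible nets are admissible.
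\end{Example}

From now on $\A$ is admissible.

\begin{Definition}\label{defbc}
A conformal boundary condition for $\A$ consists of a Hilbert space $H\neq0$, a unitary positive energy Virasoro representation $T$ of central charge $c$ on $H$, and normal representations $\pi_I$ of $\A(I)$ on $H$ for the intervals $I\Subset(0,2\pi)$. The $\pi_I$ are compatible with inclusions, and we require:
\begin{enumerate}
\item $e^{iT(f)}=\pi_I(e^{iT_0(f)})$ if the support of $f$ is contained in $I$;
\item $e^{iT(f)}$ commutes with $\pi_I(\A(I))$ if the support of $f$ is disjoint from $I$;
\item $Z(\beta)=\Tr e^{-\beta L}$ satisfies $\log Z(\beta)=O(1/\beta)$ as $\beta\to0$.
\end{enumerate}
\end{Definition}

Here $H$ is the state space of the diagonal theory on a strip, with the vacuum Cardy brane on one side and the given brane on the other. On the first side the left and right moving chiral algebras are glued. So the strip unfolds to a circle, and the second side becomes the point $\theta=0$. Conformal invariance says that the stress tensor extends over this point. Nothing is required of the other fields there.

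The $g$-factor is characterized by $Z(\beta)\sim g_0\,g\,e^{\pi^2c/6\beta}$, and the same formula holds for $Z_0$ with $g=g_0$. Accordingly we define
\begin{equation}\label{defg}
  g/g_0=\lim_{\beta\to0}Z(\beta)/Z_0(\beta)\in[0,\infty].
\end{equation}
The existence of this limit will be part of the main theorem.

Since the stress tensor does not see the marked point, we can move it.

\begin{Lemma}\label{cover}
The family $\pi_I$ extends to all intervals $I\subset\R$ of length less than $2\pi$, compatibly with inclusions, in such a way that:
\begin{enumerate}
\item $e^{iT(f)}=\pi_I(e^{iT_0(f)})$ if $f$ is supported in the image of $I$ in $S^1$;
\item $\Ad e^{iT(f)}\circ\pi_I=\pi_{\kappa I}\circ\Ad e^{iT_0(f)}$ for all $f$, where $\kappa$ is the time one flow of $f$ on $\R$;
\item the images of $\pi_{(a,b)}$ and $\pi_{(b,a+2\pi)}$ commute.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose first that the flow of $f$ keeps $I$ in a compact subset of $(0,2\pi)$. Write $f=f_1+f_2$, where $f_1$ is supported in $(0,2\pi)$ and $f_2$ vanishes near that subset. Trotter's formula and conditions (1) and (2) of Definition \ref{defbc} give (2) in this case.

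For general $I$ choose $t$ with $I-t\Subset(0,2\pi)$ and set $\pi_I=\Ad e^{itL}\circ\pi_{I-t}\circ\Ad e^{-itL_0}$. By the case just treated, this does not depend on $t$. Statement (1), and statement (2) for short times, follow by rotating $I$ into $(0,2\pi)$. Composition gives (2) in general. Finally, $(a+\epsilon,b)$ and $(b,a+2\pi-\epsilon)$ lie in a common interval of length less than $2\pi$, so their algebras commute. Letting $\epsilon\to0$ gives (3).
\end{proof}

By (1), the extended family $\pi_I$ determines $T$.

\begin{Example}\label{sym}
Let $\A=\A_{G,k}$. An integrable highest weight module $H_\lambda$ with its Sugawara stress tensor is a boundary condition with $\pi_{I+2\pi}=\pi_I$. It describes the integral conjugacy class labelled by $\lambda$, and $g/g_0=S_{0\lambda}/S_{00}$ by \cite{K}, chapter 13. For $u\in G$, choose a smooth path $p$ with $p(\theta+2\pi)=u\,p(\theta)$. Composing each $\pi_I$ with the gauge transformation $p|_I$ gives the translate of this brane by $u$. The translates of $H_0$ are the \emph{point branes}. Twisted conjugacy classes arise in the same way from modules of twisted affine Lie algebras. In all these cases $\pi_I$ and $\pi_{I+2\pi}$ have the same image. For a symmetry breaking brane they do not.
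\end{Example}

\section{The index of a boundary condition}\label{index}

Fix a conformal boundary condition. Let $P=(-\pi/2,\pi/2)$ and $P'=(\pi/2,3\pi/2)$, and set
$$
  N=\pi_P(\A(P))\ \subset\ M=\pi_{P'}(\A(P'))'.
$$
We write $[M:N]\in[1,\infty]$ for the minimal index, and we call the boundary condition \emph{elementary} if $N'\cap M=\C$. By Lemma \ref{cover}, every other interval gives an isomorphic inclusion.

Let $\xi=2\pi\cos\theta$ be the M\"obius vector field which generates the dilations of $P$. Put $D=T(\xi)$ and $D_0=T_0(\xi)$. By the Bisognano-Wichmann theorem, the modular operators of $\A(P)$ and $\A(P')$ with respect to $\Omega$ are $e^{-D_0}$ and $e^{D_0}$.

Fix an interval $O=(-\delta,\delta)\Subset P$. All normal representations of a type III factor on separable Hilbert spaces are equivalent. So there is a unitary $W:H_0\to H$ with
\begin{equation}\label{W}
  \pi_{(\delta,2\pi-\delta)}(x)=WxW^*\qquad\text{for }x\in\A((\delta,2\pi-\delta)).
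\end{equation}
In particular $M=W\A(P)W^*$. We set
$$
  d=\|e^{-D/2}W\Omega\|^2\in(0,\infty].
$$
The following argument adapts that of \cite{L2} to our situation.

\begin{Lemma}\label{weight}
The number $d$ is finite if and only if $[M:N]$ is finite. In that case there is a faithful normal positive functional $\chi$ on $M$ with $\chi(1)=d$ and modular group $\sigma_t=\Ad e^{-itD}$. The conditional expectation $E:M\to N$ which preserves $\chi$ has $\Ind E=d^2$.
\end{Lemma}

\begin{proof}
Let $\omega_P$ and $\omega_{P'}$ be the vacuum states on $N$ and on $M'$. By Lemma \ref{cover}, the group $e^{-itD}$ implements the modular group of $\omega_P$ on $N$, and the inverse modular group of $\omega_{P'}$ on $M'$. By Connes' characterization of spatial derivatives \cite{Co}, there are unique faithful normal semifinite weights $\chi$ on $M$ and $\chi'$ on $N'$ with
\begin{equation}\label{spatial}
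  \frac{d\chi}{d\omega_{P'}}=e^{-D}=\frac{d\omega_P}{d\chi'}.
\end{equation}
The vector $W\Omega$ is $\omega_{P'}$-bounded, and the associated operator $H_0\to H$ is $W$. Hence $d=\chi(WW^*)=\chi(1)$ by the definition of the spatial derivative.

The rotation $e^{i\pi L}$ carries $N$ to $M'$, $\omega_P$ to $\omega_{P'}$, and $D$ to $-D$. By uniqueness it carries $\chi'$ to $\chi$. So $\chi'(1)=d$ as well.

The modular group of $\chi$ restricts on $N$ to that of $\omega_P$. By Haagerup's theorem \cite{Ha}, we have $\chi=\omega_P\circ\mathcal E$ for an operator valued weight $\mathcal E:M\to N$. Equation (\ref{spatial}) says that $\chi'=\omega_{P'}\circ\mathcal E^{-1}$, where $\mathcal E^{-1}:N'\to M'$ is the dual weight of \cite{Ko}. Since $N$ and $M'$ are factors, $\mathcal E(1)$ and $\mathcal E^{-1}(1)$ are scalars, and both equal $d$.

If $d<\infty$, then $E=\mathcal E/d$ is a conditional expectation, and $\Ind E=E^{-1}(1)=d\,\mathcal E^{-1}(1)=d^2$. Conversely, if $[M:N]<\infty$, then $N'\cap M$ is finite dimensional. So every operator valued weight $M\to N$ is bounded \cite{Ha}, and $d<\infty$.
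\end{proof}

The next statement is a version of Mautner's lemma.

\begin{Lemma}\label{mautner}
Let $d<\infty$, and let $\mathcal V\subset M$ be a finite dimensional subspace invariant under $\sigma_t$. Then $\mathcal V$ commutes with all $\pi_I(\A(I))$ and all $e^{iT(f)}$. In the elementary case, $\mathcal V\subset\C$.
\end{Lemma}

\begin{proof}
The group $\sigma_t$ is unitary for the inner product given by $\chi$. So it suffices to treat an eigenvector $a\in\mathcal V$. Let $u(s)$ be the parabolic subgroup of the M\"obius group which fixes one endpoint of $P$, parametrized so that $u(s)P\subset P$ for $s\geq0$. Then $u(s)P'\supset P'$, so that
$$
  y(s)=U(u(s))\,a\,U(u(s))^*-a
$$
lies in $M$ for $s\geq0$. Up to a phase, $\sigma_t(y(s))$ equals $y(e^{\pm2\pi t}s)$. Hence $\chi(y(s)^*y(s))$ is constant for $s>0$. It tends to zero with $s$, and so $y(s)=0$.

The two parabolic subgroups generate the universal cover of the M\"obius group, so $a$ commutes with this group. As $a$ commutes with $\pi_{P'}(\A(P'))$, it commutes with every $\pi_I(\A(I))$. By a partition of unity and Trotter's formula it commutes with every $e^{iT(f)}$.
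\end{proof}

\begin{Prop}\label{dindex}
We have $d=[M:N]^{1/2}$. If this number is finite, the boundary condition is a finite direct sum of elementary ones.
\end{Prop}

\begin{proof}
By Lemma \ref{weight} we may assume $d<\infty$. The algebra $N'\cap M$ is finite dimensional and invariant under $\sigma_t$. By Lemma \ref{mautner}, a maximal orthogonal family of minimal projections in it splits $H$ into elementary boundary conditions. For each summand the conditional expectation is unique, and the claim follows from Lemma \ref{weight}. Both $d=\chi(1)$ and the square root of the minimal index \cite{L1} are additive under such a splitting.
\end{proof}

\section{Gibbs states}\label{gibbs}

We call a set of normal states on a von Neumann algebra \emph{uniformly normal} if $\psi(y_n^*y_n)\to0$, uniformly in $\psi$, for every bounded sequence $y_n$ which tends strongly to zero. Norm compact sets are uniformly normal. Every sequence in a uniformly normal set has a subsequence converging weakly to a normal state (\cite{Ta}, Theorem III.5.4). The Pimsner-Popa inequality $x\leq\Ind(E)\,E(x)$ for $x\geq0$ gives the following principle.

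\begin{Lemma}\label{pp}
A set of normal states on a factor is uniformly normal if its restriction to a subfactor of finite index is uniformly normal. \qed
\end{Lemma}

The analytic input for the main theorem is that a bound on the energy near an interval controls a state on that interval, whatever happens far away.

\begin{Prop}\label{compact}
Let $I\Subset J$. Let $h$ be a smooth function with $0\leq h\leq1$ which is supported in $J$ and equals $1$ near $\bar I$. For every constant $C$, the normal states $\psi$ on $\A(J)$ with $\psi(T_0(h))\leq C$ are uniformly normal on $\A(I)$.
\end{Prop}

The proof is given in section \ref{proof}.

\medskip

We now magnify the Gibbs state so that its time evolution looks like the dilations of $P$. Let $x:P\to\R$ be the coordinate with $x(0)=0$ and $\xi\partial_\theta=\partial_x$. For small $\beta$ let $P_\beta=\{|x|\leq\beta^{-1/2}\}$, and choose a diffeomorphism $\kappa_\beta$ of the circle with $\kappa_\beta(\theta)=\beta x(\theta)$ on $P_\beta$. The pull-back $f_\beta$ of the constant vector field $\beta$ under $\kappa_\beta$ agrees with $\xi$ on $P_\beta$. Define a state on the bounded operators on $H$ by
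$$
  \tau_\beta(y)=Z(\beta)^{-1}\Tr\bigl(e^{-\beta L}U(\kappa_\beta)\,y\,U(\kappa_\beta)^*\bigr).
$$
For the boundary condition $H_0$ we denote this state by $\psi_\beta$.

\begin{Lemma}\label{energy}
For every $I\Subset P$, the states $\tau_\beta\circ\pi_I$ with $\beta$ small are uniformly normal on $\A(I)$.
\end{Lemma}

\begin{proof}
Let $\langle L\rangle_\beta$ be the mean energy in the Gibbs state. Jensen's inequality gives $e^{\beta\langle L\rangle_\beta/2}\leq Z(\beta/2)/Z(\beta)$. Hence $\beta^2\langle L\rangle_\beta$ is bounded, by condition (3) of Definition \ref{defbc}.

Choose $J\Subset P$ and $h$ as in Proposition \ref{compact}, and let $\beta$ be so small that $J\subset P_\beta$. Only the constant Fourier mode of a vector field contributes to its Gibbs expectation. So (\ref{schwarz}) gives
$$
  \tau_\beta(T(h))=\frac{\beta^2\langle L\rangle_\beta}{2\pi}\int x'(\theta)^2h(\theta)\,d\theta+c\,b(\kappa_\beta,h).
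$$
The last term is bounded, since $\{\kappa_\beta,\theta\}=\{x,\theta\}$ and $\kappa_\beta'=\beta x'$ on $J$. As $T(h)=\pi_J(T_0(h))$, Proposition \ref{compact} applies.
\end{proof}

Let $\alpha_s=\Ad e^{isD_0}$. The main theorem of \cite{CLTW} states that a completely rational net on the real line has exactly one locally normal KMS state for translations at each temperature. In the coordinate $x$ it says the following: \emph{$\omega$ is the only locally normal state on the $C^*$-algebra generated by the $\A(I)$ with $I\Subset P$ which is KMS for $\alpha_s$ at inverse temperature one.}

\begin{Prop}\label{limit}
For all $I\Subset P$ and $y\in\A(I)$ we have $\psi_\beta(y)\to\omega(y)$ as $\beta\to0$.
\end{Prop}

\begin{proof}
By Lemma \ref{energy} and a diagonal argument, every sequence $\beta\to0$ has a subsequence along which $\psi_\beta$ converges, on each $\A(I)$ with $I\Subset P$, to a locally normal state $\varphi$. It suffices to show that $\varphi$ is KMS.

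Let $y,z\in\A(I)$. The state $\psi_\beta$ is KMS for $\alpha^\beta_s=\Ad e^{isT_0(f_\beta)}$. So there is a function $F_\beta$, holomorphic in the strip $0<\operatorname{Im}s<1$ and bounded by $\|y\|\|z\|$, with boundary values $\psi_\beta(y\alpha_s^\beta(z))$ and $\psi_\beta(\alpha_s^\beta(z)y)$. For fixed real $s$ and small $\beta$ we have $\alpha^\beta_s(z)=\alpha_s(z)$. Hence the boundary values converge pointwise and boundedly to the continuous functions $\varphi(y\alpha_s(z))$ and $\varphi(\alpha_s(z)y)$. By the Poisson formula, $F_\beta$ converges to a bounded holomorphic function with these boundary values.
\end{proof}

\section{Boundary entropy}\label{ent}

\subsection{The index formula}

We compare the time evolutions on $H$ and $H_0$ by means of the unitaries
$$
  v_s(f)=W^*e^{isT(f)}We^{-isT_0(f)},\qquad v_s=v_s(\xi).
$$
They satisfy $v_{s+r}=v_s\alpha_s(v_r)$. Let $O_s\Subset P$ be the interval swept out by $O$ under the flow of $\xi$ between the times $0$ and $s$.

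\begin{Lemma}\label{cocycle}
We have $v_s\in\A(O_s)$. If $f=\xi$ near $\bar O_s$, then $v_s(f)=v_s$.
\end{Lemma}

\begin{proof}
Let $y$ be localized in an interval $I\Subset(0,2\pi)$ disjoint from $\bar O_s$. Between the times $0$ and $-s$, the flow keeps $I$ inside $(\delta,2\pi-\delta)$. So (\ref{W}) and Lemma \ref{cover} give $v_syv_s^*=y$. The first claim follows by Haag duality.

Write $f=\xi+f_2$. By (\ref{W}) we have $W^*e^{irT(f_2)}W=e^{irT_0(f_2)}$, and this operator commutes with $\A(O_s)$. Put $r=s/n$ and $X=e^{irD_0}e^{irT_0(f_2)}$. Then
$$
  W^*\bigl(e^{irD}e^{irT(f_2)}\bigr)^nW=(v_rX)^n
  =v_r\,\alpha_r(v_r)\cdots\alpha_{(n-1)r}(v_r)\,X^n=v_sX^n.
$$
Letting $n\to\infty$, we get $W^*e^{isT(f)}W=v_se^{isT_0(f)}$.
\end{proof}

\begin{Theorem}\label{thm}
For every conformal boundary condition of an admissible net, the limit (\ref{defg}) exists, and
$$
  g/g_0=[M:N]^{1/2}.
$$
\end{Theorem}

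\begin{proof}
Let $W_\beta=U(\kappa_\beta)WU_0(\kappa_\beta)^*$. The constants in (\ref{schwarz}) are the same on $H$ and on $H_0$. Together with Lemma \ref{cocycle}, this gives
\begin{equation}\label{scaled}
  W_\beta^*e^{is\beta L}W_\beta e^{-is\beta L_0}=U_0(\kappa_\beta)\,v_s\,U_0(\kappa_\beta)^*
\end{equation}
as soon as $O_s$ has its closure in the interior of $P_\beta$.

Let $e_n$ and $e'_m$ be orthonormal eigenbases of $L_0$ and $L$, with eigenvalues $E_n$ and $E'_m$. Define two probability measures on $\R$ by
\begin{align*}
  \mu_\beta&=Z_0(\beta)^{-1}\sum_{m,n}|\langle e'_m,W_\beta e_n\rangle|^2\,e^{-\beta E_n}\,\delta_{\beta(E'_m-E_n)},\\
  \nu_\beta&=Z(\beta)^{-1}\sum_{m,n}|\langle e'_m,W_\beta e_n\rangle|^2\,e^{-\beta E'_m}\,\delta_{\beta(E'_m-E_n)}.
\end{align*}
They are related by
\begin{equation}\label{jar}
  e^{-t}\,d\mu_\beta(t)=\frac{Z(\beta)}{Z_0(\beta)}\,d\nu_\beta(t),
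\end{equation}
whose integral is Jarzynski's identity. By (\ref{scaled}), for bounded $s$ and small $\beta$ their characteristic functions are
$$
  \int e^{ist}d\mu_\beta(t)=\psi_\beta(v_s),\qquad
  \int e^{ist}d\nu_\beta(t)=\tau_\beta(Wv_sW^*).
$$

By Proposition \ref{limit}, the first of these converges to $\omega(v_s)=\langle W\Omega,e^{isD}W\Omega\rangle$. So $\mu_\beta$ converges weakly to the spectral measure $\mu$ of $D$ in the vector $W\Omega$. Fatou's lemma and (\ref{jar}) give
$$
  \liminf_{\beta\to0}\frac{Z(\beta)}{Z_0(\beta)}\geq\int e^{-t}d\mu(t)=d.
$$
By Proposition \ref{dindex}, this proves the theorem if $[M:N]=\infty$.

Now let $[M:N]<\infty$. Choose $I=(a,b)\Subset P$ containing $O_1$ and $O_{-1}$. The factor $W\A(I)W^*$ is the commutant of the image of $\pi_{(b,a+2\pi)}$, so it contains $\pi_I(\A(I))$ with finite index. By Lemmas \ref{energy} and \ref{pp}, the states $\tau_\beta$ are uniformly normal on it. Since $v_s\to1$ strongly as $s\to0$, the characteristic functions of the $\nu_\beta$ tend to $1$ as $s\to0$, uniformly for small $\beta$. Hence the family $\nu_\beta$ is tight.

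Given $\epsilon>0$, choose a continuous function $0\leq q\leq1$ of compact support with $\int q\,d\nu_\beta\geq1-\epsilon$ for all small $\beta$. Then (\ref{jar}) gives
$$
  (1-\epsilon)\limsup_{\beta\to0}\frac{Z(\beta)}{Z_0(\beta)}
  \leq\lim_{\beta\to0}\int q(t)e^{-t}d\mu_\beta(t)\leq\int e^{-t}d\mu(t)=d.
$$
So the limit equals $d=[M:N]^{1/2}$.
\end{proof}

The restriction on the values of the index (\cite{Jo}, and \cite{Ko} for type III) now yields:

\begin{Corollary}\label{values}
The ratio $g/g_0$ belongs to $\{2\cos(\pi/n)~|~n\geq3\}\cup[2,\infty]$. In particular, either $g=g_0$ or $g\geq\sqrt2\,g_0$. \qed
\end{Corollary}

\begin{Example}
The value $2\cos(\pi/n)$ is attained by the conjugacy class of spin $1/2$ in $SU(2)$ at level $n-2$.

By folding, the corollary also applies to conformal interfaces. For defect lines in the Ising model we have $g_0=1/2$. The elementary defects listed in \cite{OA} have $g=1/2$, $1/\sqrt2$, $1$ and $\sqrt2$. The corresponding indices are $1$, $2$, $4$ and $8$, and the continuous families occur at $4$ and $8$.
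\end{Example}

\subsection{The lightest branes}

\begin{Theorem}\label{light}
Suppose that $g<\sqrt2\,g_0$. Then $g=g_0$, and there is an automorphism $\gamma$ of the net $\A$ with $\pi_{I+2\pi}=\pi_I\circ\gamma$ for all $I$. Moreover:
\begin{enumerate}
\item For $\A=\A_{G,k}$ the boundary condition is a point brane. The only exceptions occur for $E_8$ at level two, where it may also be a translate of the brane labelled by the non-trivial simple current.
\item For the Moonshine net, where $g_0=1$, the boundary condition is determined up to isomorphism by the element $\gamma$ of the Monster.
\end{enumerate}
\end{Theorem}

\begin{proof}
By Theorem \ref{thm} and Corollary \ref{values} we have $N=M$. By covariance, the images of $\pi_{(a,b)}$ and $\pi_{(b,a+2\pi)}$ are each other's commutants for all $a$ and $b$. Using this twice, we see that $\pi_I$ and $\pi_{I+2\pi}$ have the same image. So $\gamma_I=\pi_I^{-1}\circ\pi_{I+2\pi}$ is an automorphism of $\A(I)$.

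These automorphisms are compatible with inclusions and with the M\"obius group. In particular $\gamma_{I+2\pi}=\gamma_I$. The normal state $\omega\circ\gamma_I$ is invariant under the modular group of $\A(I)$, which is ergodic, and so it equals $\omega$. By the Reeh-Schlieder theorem, the unitary $y\Omega\mapsto\gamma_I(y)\Omega$ does not depend on $I$. It defines $\gamma$.

Thus $\pi$ is a $\gamma$-twisted representation of index one, that is, an invertible object of degree $\gamma$ in the braided crossed category of \cite{Mu}. Two invertible objects of the same degree differ by an invertible untwisted sector. The Moonshine net has no non-trivial sectors, and its automorphism group is the Monster \cite{KL2}. This proves (2).

The automorphisms of $\A_{G,k}$ are those of the Lie algebra of $G$ \cite{CKLW}. For an untwisted sector $\sigma$, the crossed braiding gives $\gamma(\sigma)\otimes\pi\cong\pi\otimes\sigma\cong\sigma\otimes\pi$. Since $\pi$ is invertible, $\gamma$ fixes every sector. Every non-trivial diagram automorphism moves a fundamental weight of level one. Hence $\gamma=\Ad u$ for some $u\in G$.

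Translating by $u^{-1}$ as in Example \ref{sym}, we obtain an ordinary representation of $\A_{G,k}$ of index one. By \cite{He2} it is some $H_\lambda$, and by Theorem \ref{thm} we have $S_{0\lambda}=S_{00}$. So $\lambda$ is a simple current. By \cite{Fu}, apart from $E_8$ at level two, the simple currents are the translates of $H_0$ by the center of $G$. This proves (1).
\end{proof}

The branes in (2) are the ones constructed in \cite{CGH}. Hence Corollary \ref{values} and Theorem \ref{light} establish the conjecture of \cite{FKS2} for boundary conditions in the sense of Definition \ref{defbc}. They also show that no such boundary condition has $1<g<\sqrt2$.

\subsection{Branes which are lighter than two points}

The observables which a boundary condition reflects into observables form the subnet
$$
  \A_1(I)=\{y\in\A(I)~|~\pi_{I+2\pi}(y)\in\pi_I(\A(I))\}.
$$
It contains the Virasoro net, and for a symmetric brane it is all of $\A$.

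\begin{Theorem}\label{rational}
If $g<2g_0$, then $\A_1$ has finite index in $\A$ and is completely rational.
\end{Theorem}

\begin{proof}
Subnets of finite index in a completely rational net are completely rational \cite{L3}. So it suffices to show that $N\cap\widetilde N$ has finite index in $M$, where $\widetilde N=\pi_{P+2\pi}(\A(P))$.

We have $d<2$, so the boundary condition is elementary. The inclusion $\widetilde N\subset M$ is obtained from $N\subset M$ by rotating by $\pi$ and passing to commutants. Hence both inclusions have index $d^2<4$ and therefore finite depth. Both subfactors are invariant under $\sigma_t$. Let $E$ and $\widetilde E$ be the conditional expectations onto them which preserve $\chi$, and let $\Phi_n=(E\widetilde E)^n$. By von Neumann's theorem on alternating projections, $\Phi_n$ converges pointwise to the conditional expectation $\Phi_\infty$ onto $N\cap\widetilde N$. All these maps commute with $\sigma_t$.

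\smallskip
\emph{Step 1: only finitely many sectors occur.}
Identify $M$ with $\A(P)$ by means of $W$. Then $N$ and $\widetilde N$ are the images of endomorphisms $\rho$ and $\tilde\rho$ of $\A(P)$. Replacing $W$ by another unitary which intertwines the actions of $\A(P')$ changes them by inner automorphisms.

If we choose a unitary which intertwines $\pi_{(0,3\pi/2)}$ with the vacuum representation, then $\rho$ becomes the identity on $\A((0,\pi/2))$. By Haag duality it then maps $\A((-\pi/2,0))$ into itself. The conjugate $\bar\rho$ has a representative of the same form. Indeed, it comes from the conjugate Hilbert space, with the actions transported by the modular conjugation of $\A(P)$. This conjugation acts as the reflection $\theta\mapsto\pi-\theta$, which preserves the interval $(-\pi/2,3\pi/2)$.

In the same way, $\tilde\rho$ and its conjugate have representatives which are the identity on $\A((-\pi/2,0))$ and preserve $\A((0,\pi/2))$. By strong additivity, endomorphisms of the two kinds commute.

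So the canonical endomorphisms $\Gamma$ and $\widetilde\Gamma$ of the two inclusions commute as sectors. By finite depth, all the $(\Gamma\widetilde\Gamma)^n$ decompose into members of one finite set $\rho_1,\dots,\rho_r$ of inequivalent irreducible endomorphisms of finite index. We have $E=w^*\Gamma(\cdot)w$ for an isometry $w\in M$, and likewise for $\widetilde E$ \cite{L1}. Hence
\begin{equation}\label{kraus}
  \Phi_n=\sum_{i=1}^r\sum_a V_{n,i,a}^*\,\rho_i(\cdot)\,V_{n,i,a}
\end{equation}
with finitely many $V_{n,i,a}\in M$. For fixed $n$ and $i$ we may take them linearly independent. Then (\ref{kraus}) is the minimal Stinespring dilation, so their span $\mathcal V_{n,i}$ is determined by $\Phi_n$.

\smallskip
\emph{Step 2: the space $\mathcal V_i=\sum_n\mathcal V_{n,i}$ is finite dimensional.}
We use an argument of the kind found in \cite{ILP}. Let $\phi_i$ be the left inverse of $\rho_i$, and let $u_t$ be the Connes cocycle of $\chi$ with respect to $\chi\circ\phi_i$. Then
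$$
  \sigma_t\rho_i\sigma_{-t}=\Ad u_t\circ\rho_i,\qquad
  \sigma_t\phi_i=\phi_i\circ\Ad u_t^*\circ\sigma_t.
$$
Since $\Phi_n$ commutes with $\sigma_t$, the space $\mathcal V_{n,i}$ is invariant under $V\mapsto u_t^*\sigma_t(V)$. It follows that for $V,V'\in\mathcal V_i$, the elements $V^*V'$ and $\phi_i(VV'^*)$ lie in finite dimensional $\sigma_t$-invariant subspaces of $M$. By Lemma \ref{mautner} they are scalars.

Thus $V^*V'$ is an inner product on $\mathcal V_i$, and an orthonormal family $V_1,\dots,V_m$ consists of isometries with orthogonal ranges. Let $\lambda_i$ be the index of $\rho_i$. The Pimsner-Popa inequality gives $\phi_i(V_aV_a^*)\geq\lambda_i^{-1}$. Summing over $a$, we get $m\leq\lambda_i$.

\smallskip
\emph{Step 3: passage to the limit.}
Fix orthonormal bases $V_{i,a}$ of the $\mathcal V_i$. Every $\Phi_n$ has the form
$$
  \sum_{i,a,b}c^i_{ab}\,V_{i,a}^*\,\rho_i(\cdot)\,V_{i,b}
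$$
with positive semidefinite matrices $c^i$ of total trace one. These matrices range over a compact set, so $\Phi_\infty$ has the same form.

The algebra $Q=N\cap\widetilde N$ is a factor, because its center is fixed by $\sigma_t$. The Stinespring bimodule of $\Phi_\infty$ is $L^2(M)\otimes_QL^2(M)$, and we have just shown that it is contained in a finite sum of bimodules of finite index. Hence $[M:Q]<\infty$.
\end{proof}

\begin{Remark}
The constant $2$ cannot be increased. The direct sum of the point branes at $1$ and at $u\in G$ has $g=2g_0$. Its subnet $\A_1$ consists of the fixed points of $\Ad u$, which has infinite index when $\Ad u$ has infinite order. For $g\geq2g_0$ we obtain the formula of Theorem \ref{thm}, but no classification.
\end{Remark}

\subsection{Proof of Proposition \ref{compact}}\label{proof}

Every normal state on $\A(J)$ is given by a vector in $H_0$. The operator $T_0(h)$ is bounded below, and the smooth vectors are a core for it. So, after increasing $C$ by one, it suffices to consider the states given by smooth unit vectors $\eta\in H_0$ with $\langle\eta,T_0(h)\eta\rangle\leq C$.

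We first reduce to free fermions. The statement passes from a net to the subnet of a unitary vertex subalgebra. Indeed, the vacuum space of the subnet is a subspace of that of the net, and its stress tensor is the compression of the larger one \cite{CKLW}. The statement also passes from $\B_0$ to a conformal extension $\B$ of finite index. Here the stress tensors agree, and we apply Lemma \ref{pp}. By Definition \ref{adm}, it remains to treat $\A=\F_m$, and we may take $m$ even.

The idea is to copy the state on $I$ into a second system which is in the vacuum far away from $I$. Consider the conformal inclusion $\F_m\otimes\F_m\subset\F_{2m}$. The vacuum space of $\F_{2m}$ is
$$
  (H_0\otimes H_0)\oplus(H_v\otimes H_v),
$$
where $H_v$ is the vector sector. Its stress tensor is the sum $T^{(1)}+T^{(2)}$ of the stress tensors of the two factors. Let
$$
  R=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\in\mathfrak{so}(2m).
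$$
Choose a smooth function $\phi$ which equals $\pi/2$ near $\bar I$ and is supported in an interval on a neighbourhood of whose closure $h=1$. Let $V$ be a unitary implementing the loop $\exp(\phi(\theta)R)$. Over $I$ this loop exchanges the two copies of $\mathfrak{so}(m)$, so that
\begin{equation}\label{swap}
  V^*(1\otimes y)V=y\otimes1\qquad\text{for }y\in\F_m(I).
\end{equation}

We estimate the energy of the second factor in the vector $\zeta=V(\eta\otimes\Omega)$. The unitary $V$ preserves smooth vectors. Conjugation by $V$ changes $T^{(1)}(h)+T^{(2)}(h)$ by a constant and by the current $R$ smeared with $\pm\phi'$. This current exchanges the two summands of the vacuum space, so its expectation in $\eta\otimes\Omega$ vanishes. Since $T^{(1)}(h)$ is bounded below, we get
$$
  \langle\zeta,T^{(2)}(h)\zeta\rangle\leq\langle\eta,T_0(h)\eta\rangle+C'\leq C+C'
$$
with $C'$ independent of $\eta$. On the other hand, $1-h$ and $\phi$ have disjoint supports. So $V$ commutes with $T^{(2)}(1-h)$, and
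$$
  \langle\zeta,T^{(2)}(1-h)\zeta\rangle=\langle\Omega,T_0(1-h)\Omega\rangle=0.
$$
Adding these, we find $\langle\zeta,T^{(2)}(1)\zeta\rangle\leq C+C'$.

Thus the reduced density matrix of $\zeta$ on the second factor $H_0\oplus H_v$ has mean energy at most $C+C'$. The Hamiltonian on $H_0\oplus H_v$ has compact resolvent, so such density matrices form a compact set in the trace norm. By (\ref{swap}), the reduced density matrix of $\zeta$ induces on $\F_m(I)$ the state given by $\eta$. Hence these states lie in a norm compact set, and they are uniformly normal. \qed

\end{document}
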